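# Finite spectra split off the product of their K(n)-localizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hopkins' chromatic splitting conjecture implies that the $p$-completion of a finite spectrum is a retract of the product of its $K(n)$-localizations. The conjecture was recently disproved, even in its weak form. We prove that this consequence is nevertheless true, at every prime and for every infinite set of heights. In fact a single sufficiently large height detects all maps between two given finite spectra, and detects whether they are equivalent. The main step compares the Adams–Novikov $E_2$-term with the cohomology of the Morava stabilizer group as the height tends to infinity.

## 1. Introduction

Fix a prime $p$. All spectra are $p$-local, $S$ is the sphere, and $X_p$ is the $p$-completion of $X$.

The weak chromatic splitting conjecture predicts that $L_{n-1}S_p\to L_{n-1}L_{K(n)}S$ has a retraction. Hovey [Ho] showed that it implies a local-to-global principle: for finite $X$, the map
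$$X_p\longrightarrow \prod_n L_{K(n)}X$$
is the inclusion of a summand (see also [Ba, §5]). Chromatic convergence recovers $X$ from its $K(n)$-localizations together with all the gluing data. The principle says that the gluing data are not needed to detect maps.

**Previous results.**

- The weak conjecture holds for $n\le2$; see [BGH] and its references. Barthel, Heard and Valenzuela [BHV] proved an analogue for Noetherian ring spectra.
- The conjecture holds rationally [BSSW]. Its weak form holds after $K(n-1)$-localization when $p-1\nmid n-1$ [BM+]. For $p>n+1$, the spectrum $L_{n-1}L_{K(n)}S$ has a filtration by the predicted pieces [O1].
- The weak conjecture is false for $n=p\ge5$ and for $n=p+1\geq 8$ [O2]. Hovey's route to the principle is therefore closed.
- The closest unconditional result is Minami's [Mi]. For finite $X$, the map $L_mX\to L_hX$ factors through $L_{K(k+1)\vee\dots\vee K(m)}X$ once $m-k$ is large in terms of $h$. This uses arbitrarily many consecutive heights, glued together.

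To my knowledge the principle has remained open at every prime. So has its special case that each nonzero element of $\pi_*S$ is nonzero in some $\pi_*L_{K(n)}S$. We prove both.

**Theorem A.** *Let $\mathcal N$ be an infinite set of positive integers. For finite $X$, the map $X_p\to\prod_{n\in\mathcal N}L_{K(n)}X$ has a retraction, natural in $X$.*

**Theorem B.** *Let $X$ and $X'$ be finite spectra. For all sufficiently large $n$:*

1. *The map $[X,X']\otimes\mathbb Z_p\to[L_{K(n)}X,L_{K(n)}X']$ is injective.*
2. *Every map $L_{K(n)}X\to L_{K(n)}X'$ induces the same homomorphism on $K(n)_*$ as some map $X\to X'$.*
3. *If $L_{K(n)}X\simeq L_{K(n)}X'$, then $X\simeq X'$.*

For example, $\beta_1^{(p-1)^2}$ is nonzero at height $p-1$ and zero at height $p$ when $p\ge5$ [O2]. By Theorem B it is nonzero again at all large heights.

Let $E=E_n$ be Morava $E$-theory, with residue field $\kappa=\mathbb F_{p^n}$, maximal ideal $\mathfrak m\subset E_0$ and extended stabilizer group $G=\mathbb G_n$. Restriction and cup product give maps
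$$\mu_j:\ \bigoplus_i H^i(G,\kappa)\otimes \operatorname{Ext}^{s-i,2d}_{BP_*BP}(BP_*,BP_*/p)\longrightarrow H^s\big(G,E_{2d}/(p,\mathfrak m^j)\big).$$
Our algebraic result says that they become a pro-isomorphism as $n\to\infty$.

**Theorem C.** *Given $s$, $d$ and $j$, there is $j'\ge j$ with the following property for all sufficiently large $n$. The map $\mu_{j'}$ is injective, and every class in its target reduces modulo $\mathfrak m^j$ to a class in the image of $\mu_j$.*

There is also an unstable consequence.

**Corollary D.** *Let $X,X'$ be finite spectra and $k\ge0$. A map $f:X\to X'$ is null if the pointed map $\Omega^\infty\tau_{\ge k}f$ is null. If $\Omega^\infty\tau_{\ge k}X\simeq\Omega^\infty\tau_{\ge k}X'$ as pointed spaces, then $X\simeq X'$.*

We give no explicit bound on $n$. We also do not prove that $L_hS_p\to L_hL_{K(n)}S$ splits for $n\gg h$.

**Method.** Section 3 bounds the base-$p$ digit sums of the degrees in the cohomology of certain Frobenius kernels. Section 4 deduces vanishing theorems for $G$. Section 5 proves Theorem C by descent along a relative Frobenius map. Section 6 passes to homotopy groups.

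The use of digit sums goes back to Quillen [Qu], and the comparison with Frobenius kernels is inspired by generic cohomology [CPSK]. The Koszul–de Rham induction in Section 4 is borrowed from [FLS]. The last step of Theorem A is the phantom-map argument of [BHV], which draws on Margolis and Sadofsky.

## 2. Notation and standard facts

**Digits.** Let $\sigma(x)$ be the base-$p$ digit sum of $x\ge0$. It is subadditive. We use the following fact:
$$\text{a positive multiple of }p^n-1\text{ has digit sum at least }n(p-1).\tag{2.1}$$
Indeed, replacing $y_0+p^ny_1$, where $0\le y_0<p^n$, by $y_0+y_1$ does not increase $\sigma$. Repeating this operation ends at $p^n-1$.

**Formal groups.** In Sections 2–5, internal degrees are half the topological ones. Let $(A,\Gamma)=(BP_*/p,BP_*BP/p)$, so that $|v_i|=|t_i|=p^i-1$. Let $I=(v_1,v_2,\dots)$. By [Ra, §4.3],
$$\Delta t_i\equiv\sum_{j\geq 0} t_j\otimes t_{i-j}^{p^j}\pmod I,\qquad \eta_Rv_i\equiv\sum_{j\ge1}v_jt_{i-j}^{p^j}\pmod{I^2}.\tag{2.2}$$

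Let $(A_m,\Gamma_m)$ be the sub-Hopf algebroid generated by the $v_i$ and $t_i$ with $i\le m$. Write $\mathcal M$ and $\mathcal M_m$ for the associated stacks, with the grading included. Thus $\mathcal M$ is the moduli stack of formal groups over $\mathbb F_p$, and each $\mathcal M_m$ is a smooth Artin stack.

Quasi-coherent sheaves are graded right comodules. The shift $\Sigma^d$ raises degrees by $d$, and $\omega^d=\Sigma^{-d}\mathcal O$. The Ext groups in Theorem C are $H^*(\mathcal M,\omega^d)$.

**Morava's theory.** Write $E_*/p=R[u^{\pm1}]$, where $R=\kappa[[u_1,\dots,u_{n-1}]]$ has maximal ideal $\mathfrak n$. The group $G$ acts on $\operatorname{Spec}R$ over $\mathcal M$. Let $\xi$ denote the closed point, and also its images in $\mathcal M$ and $\mathcal M_m$.

For a complex $L$ on $\mathcal M$, the continuous cohomology $H^*(G,\xi^*L)$ is the internal degree zero cohomology of the Hopf algebra
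$$\Sigma(n)=\mathbb F_p[v_n^{\pm1}][t_1,t_2,\dots]/(t_i^{p^n}-v_n^{p^i-1}t_i),$$
with coefficients in the derived pullback of $L$ [Ra, §§6.1–6.2].

A *$G$-representation* is a finite-dimensional $\kappa$-vector space with a continuous semilinear action. Put $\kappa(\lambda)=\xi^*\Sigma^\lambda\mathcal O$. It depends only on $\lambda$ modulo $p^n-1$.

The group $G$ is an extension of $\kappa^\times\rtimes\operatorname{Gal}(\kappa/\mathbb F_p)$ by a pro-$p$ group. So every $G$-representation has a filtration with quotients $\kappa(\lambda)$, and we call these $\lambda$ its *weights*. The Frobenius twist $Y\mapsto Y^{(1)}$ multiplies weights by $p$. It is invertible and does not change cohomology.

**Vector groups.** Let $D$ be a vector space in characteristic $p$, and let $q=p^a$. Consider the Hopf algebra $\operatorname{Sym}(D)/(z^q:z\in D)$, with $D$ primitive. Its cohomology is $GL(D)$-equivariantly isomorphic to
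$$\bigotimes_{e=0}^{a-1}\Lambda(D^{(e)})\otimes\operatorname{Sym}(D^{(e+1)})\quad(p>2),\qquad\qquad \bigotimes_{e=0}^{a-1}\operatorname{Sym}(D^{(e)})\quad(p=2).\tag{2.3}$$
For $p>2$, the exterior generators have cohomological degree 1 and the symmetric generators have degree 2. For $p=2$, all generators have degree 1. See [Ja, I.4.27].

## 3. Digit sums in the cohomology of Frobenius kernels

Let $U=\operatorname{Spec}(\Gamma/I)=\operatorname{Spec}\mathbb F_p[t_1,t_2,\dots]$. Let $U_e$ be its $e$-th Frobenius kernel, defined by $t_i^{p^e}=0$. Frobenius identifies $U/U_e$ with $U$.

Representations of $U$ are graded and may be infinite-dimensional. The twist $N^{(e)}$ has its degrees multiplied by $p^e$. A representation on which $U_e$ acts trivially is uniquely of the form
$$\bigoplus_{0\le r<p^e}\Sigma^rN_r^{(e)}.\tag{3.1}$$

Let $V$ have basis $w_0,w_1,\dots$, with $|w_i|=p^i$ and coaction
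$$w_i\mapsto\sum_{j\le i}w_j\otimes t_{i-j}^{p^j}.$$
Then $V^{(e)}=V/\langle w_0,\dots,w_{e-1}\rangle$. Put $V'=\Sigma^{-1}V^{(1)}$. By (2.2), $I/I^2\cong V'$.

The coadjoint representation of $U$, with basis $dt_i$, is also $V'$. To see this, regard $U$ as the group of triangular matrices $g_{ji}=t_{i-j}^{p^j}$. An element $h\in U_1$ differs from the identity only in row 0, and
$$(g^{-1}hg)_{0i}=\sum_{j\ge1}h_{0j}g_{ji}\qquad(i\geq1).$$
This also shows that $\mathcal O(U_1)=\operatorname{Sym}(V')/(z^p:z\in V')$, equivariantly and with $V'$ primitive.

Let $\mathcal P$ be the class of representations having a finite filtration by subquotients of representations $\Sigma^dV^{\otimes b}$, with $d\in\mathbb Z$ and $b\ge0$. It is closed under subquotients, extensions, shifts, tensor products and twists.

The first lemma is a form of the local noetherianity of unstable modules [Sc]. We include a proof.

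**Lemma 3.1.** *Every $N\in\mathcal P$ is artinian. Consequently, for large $e$, the space $N^{U_e}$ equals $N^U$ and is finite-dimensional.*

*Proof.* The graded dual of $V^{\otimes b}$ is the space $M_b$ of polynomials in $x_1,\dots,x_b$ that are additive in each variable. Its operations substitute $\sum_it_ix_l^{p^i}$ for each $x_l$ and extract the coefficient of a monomial in the $t_i$. We show by induction on $b$ that $M_b$ is noetherian. The case $b=0$ is clear.

Put $\phi f=f^p$. This identifies the submodules of $M_b$ with those of $\phi M_b$. If $f$ has degree $k$, then $\phi f$ is the coefficient of $t_1^k$. So every submodule is stable under $\phi$.

Filter each tensor factor by $\phi M_1\subset M_1$. This gives $M_b/\phi M_b$ a finite filtration by shifts of modules $\phi M_{b'}$ with $b'<b$. Hence $M_b/\phi M_b$ is noetherian.

Let $L^1\subset L^2\subset\cdots$ be submodules of $M_b$. Let $\bar L^k_e$ be the image of $\phi^{-e}(L^k)$ in $M_b/\phi M_b$. These submodules increase with both $k$ and $e$. So for large $k$ they are independent of $k$, simultaneously for all $e$. They are the graded pieces of $L^k$ for the filtration $\phi^eM_b$, which is finite in each degree. Thus the chain $L^k$ stabilizes.

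Finally, the $N^{U_e}$ form a descending chain of subrepresentations with intersection $N^U$. An artinian trivial representation is finite-dimensional. ∎

**Lemma 3.2.** *If $N\in\mathcal P$, then $H^j(U_e,N)$ has the form (3.1) with all $N_r\in\mathcal P$.*

*Proof.* By the Hochschild–Serre spectral sequence it suffices to treat $e=1$. Among representations of $U/U_1$, those of the required form are closed under subquotients, extensions, shifts and tensor products. They include $V'$. By (2.3) they therefore include $H^j(U_1,\mathbb F_p)$.

Since $V$ is an extension of $V^{(1)}$ by a line, $N$ has a finite filtration whose quotients $N'$ are of the required form. For each of these, $H^j(U_1,N')=H^j(U_1,\mathbb F_p)\otimes N'$. The long exact sequences finish the proof. ∎

**Lemma 3.3.** *Let $N\in\mathcal P$ be concentrated in degrees $\ge0$, and fix $s$. There is $b$ such that, for every $a$ and every internal degree $\delta$ occurring in $H^s(U_a,N)$, the lowest $a$ digits of $\delta$ have sum at most $b$.*

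*Proof.* We induct on $s$, for all $N$ at once. Choose $e\ge1$ as in Lemma 3.1. The values $a<e$ are harmless, so assume $a\geq e$.

Write $H^j(U_e,N)=\bigoplus_r\Sigma^rN_{j,r}^{(e)}$. Each $N_{j,r}$ lies in $\mathcal P$ and is concentrated in degrees $\ge0$. By the Hochschild–Serre spectral sequence,
$$\delta=r+p^e\delta',\qquad\text{where }\delta'\text{ occurs in }H^{s-j}(U_{a-e},N_{j,r})$$
for some $j\le s$ and $r<p^e$. The terms with $j\ge1$ involve finitely many representations. By induction they satisfy a bound $b'$ independent of $a$.

Suppose first that $N=\mathbb F_p$, and take $e=1$. The term $j=0$ gives $\delta=p\delta'$, with $\delta'$ occurring in $H^s(U_{a-1},\mathbb F_p)$. Multiplication by $p$ preserves digit sums. Induction on $a$ therefore gives the bound $b'$ for this term too.

For general $N$, the term $j=0$ has coefficients in $N^U$. This is a finite sum of nonnegative shifts of $\mathbb F_p$. The preceding case and subadditivity of $\sigma$ give the bound. ∎

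**Proposition 3.4.** *Let $N\in\mathcal P$ be concentrated in degrees $\ge s+2$. There is $b$ such that, for large $n$ and $i\le s$, every degree occurring in $H^i(U_n,N)$ is congruent modulo $p^n-1$ to a positive integer of digit sum at most $b$.*

*Proof.* All bounds below are independent of $n$. Let $\delta$ be such a degree, and put $\delta'=\delta-(s+2)\ge0$.

Filter $N$ by degree and $U_n$ by Frobenius kernels. By (2.3), $\delta$ is a degree of $N$ plus at most $s$ numbers $p^l-p^e$ with $e\le n$. Hence, for large $n$, we can write $\delta'=x-z$, where $x\geq0$ has bounded digit sum and $0\le z\le(s+1)p^n$.

Put $y=\delta'+(s+1)p^n$. Its lowest $n$ digits have bounded sum, by Lemma 3.3 applied to $\Sigma^{-s-2}N$. Also
$$0\le\lfloor y/p^n\rfloor-\lfloor x/p^n\rfloor\le s+1,$$
so its remaining digits have bounded sum. The required positive integer is $y+1=\delta+(s+1)(p^n-1)$. ∎

## 4. Vanishing theorems for the stabilizer group

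### 4.1. Degeneration to a Frobenius kernel

**Proposition 4.1.** *Let $L$ be a complex on $\mathcal M$. Suppose that over $A$ it is quasi-isomorphic to a finite complex of bounded-below free graded modules, in cohomological degrees $\ge0$. Suppose also that the cohomology of $\bar L=L\otimes^{\mathbf L}_A\mathbb F_p$ lies in $\mathcal P$ and has internal degrees $\ge s+2$. Then, given $b$, for all large $n$ we have*
$$H^i(G,\xi^*L\otimes\kappa(x))=0\qquad\text{for all }i\le s\text{ and all }x\ge0\text{ with }\sigma(x)\le b.$$

*Proof.* The image of $\Gamma$ in $\Sigma(n)$ is
$$\Theta=\mathbb F_p[v_n][t_1,t_2,\dots]/(t_i^{p^n}-v_n^{p^i-1}t_i).$$
This is a Hopf algebra, free over $\mathbb F_p[v_n]$, with $\Theta/v_n=\mathcal O(U_n)$.

Let $\mathsf H^{i,\delta}$ be the cohomology of $\Theta$ with coefficients in the derived pullback of $L$. It vanishes for $\delta\ll0$. There are exact sequences
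$$\mathsf H^{i,\delta-(p^n-1)}\xrightarrow{v_n}\mathsf H^{i,\delta}\longrightarrow H^i(U_n,\bar L)_\delta .$$

Suppose $i\le s$ and $\delta\equiv-x\pmod{p^n-1}$. If the last group were nonzero, Proposition 3.4 would produce a positive multiple of $p^n-1$ with bounded digit sum. For large $n$ this contradicts (2.1).

So $v_n$ is surjective in all these degrees. Since $\mathsf H^{i,*}$ is bounded below, it vanishes in all these degrees. The group in the statement is the degree $-x$ part of $v_n^{-1}\mathsf H^{i,*}$. ∎

**Corollary 4.2.** *Fix $s$ and an integer $\lambda>0$. For large $n$, $H^i(G,\kappa(\lambda))=0$ for all $i\le s$.*

*Proof.* After Frobenius twisting we may assume $\lambda\ge s+2$. Take $L=\Sigma^\lambda\mathcal O$. ∎

### 4.2. The relative cotangent space

Let $m<n$. The affine map $\operatorname{Spec}R\to\mathcal M_m$ corresponds to the comodule algebra
$$B=(E_*/p)\otimes_{A_m}\Gamma_m=R[u^{\pm1},t_1,\dots,t_m].$$
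It is an $A_m$-algebra through $\eta_R$, and it has a commuting action of $G$. Put $\bar B=B/\mathfrak nB$.

Set $x_i=\eta_Rv_i$ for $i\le m$, and $x_i=v_i$ for $m<i<n$. These elements generate $\mathfrak nB$. The ring $\Gamma_m$ is polynomial on the $\eta_Rv_i$ and $t_i$, so
$$\kappa[u^{\pm1},u_i,t_i]=\kappa[u^{\pm1},x_i,t_i].$$
It follows that $u$, the $t_i$ and the $x_i$ form a $p$-basis of $B$. The cotangent complex of $B$ over $A_m$ is the free module $\Omega=\Omega_{B/A_m}$ on the differentials of the $n$ elements
$$(y_1,\dots,y_n)=(u,t_1,\dots,t_m,x_{m+1},\dots,x_{n-1}).\tag{4.1}$$

Let $D_m$ be the fibre at $\xi$ of the cotangent complex of $\operatorname{Spec}R\to\mathcal M_m$. It is an $n$-dimensional $G$-representation, and $\Omega/\mathfrak n\Omega=\bar B\otimes_\kappa D_m$. It lies in an exact triangle
$$\xi^*\mathbb L_{\mathcal M_m}\to\mathfrak n/\mathfrak n^2\to D_m.\tag{4.2}$$

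The cotangent complex $\mathbb L_{\mathcal M_m}$ is represented over $A_m$ by
$$\bigoplus_{1\le i\le m}A_m\,dv_i\longrightarrow\bigoplus_{0\le i\le m}A_m\,dt_i,$$
in cohomological degrees 0 and 1. Here $t_0$ is the coordinate on the multiplicative group that gives the grading. Modulo $I$ the differential vanishes, and the cohomology consists of $I/I^2$ and the coadjoint representation. In particular, all weights of $\mathfrak n/\mathfrak n^2$ and of $D_m$ have the form $p^i-1$.

Call a $G$-representation *$b$-bounded* if each of its weights is congruent to some $x-c$ with $x\ge0$, $\sigma(x)\le b$ and $0\le c\le b$.

A *family* assigns a representation $Z$ of $\mathbb G_n$ to each pair $m<n$. It is *bounded* if all its members are $b$-bounded for a single $b$. It is *null* if for all $s$ and $b$ there is $m_0$ with the following property: for each $m\ge m_0$ and all $n$ large in terms of $s,b,m$,
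$$H^i(G,Z\otimes Y)=0\qquad\text{for all }i\le s\text{ and all }b\text{-bounded }Y.$$

The families $D_m$ and $\mathfrak n/\mathfrak n^2$ are bounded. Bounded families are closed under subquotients, tensor products and twists. The tensor product of a null family and a bounded family is null.

The twist of a null family is also null. Indeed, the inverse twist of a $b$-bounded representation is $pb$-bounded, because
$$x-c\equiv p\big(p^{n-1}(x+(p-1)c)-c\big)\pmod{p^n-1}.$$

**Proposition 4.3.** *For each $k\ge1$, the families $\operatorname{Sym}^kD_m$ and $\Lambda^kD_m$ are null.*

*Proof.* First let $k=1$. Let $\mathbb L_{\mathcal M}$ be the colimit of the pullbacks of the $\mathbb L_{\mathcal M_l}$ to $\mathcal M$. Let $L_m$ be the cone of the map to it from the pullback of $\mathbb L_{\mathcal M_m}$. The complex $L_m$ does not depend on $n$.

The dual of $\xi^*\mathbb L_{\mathcal M}$ computes the infinitesimal automorphisms and the first-order deformations of the Honda formal group. By Lubin–Tate theory, the natural equivariant map $\xi^*\mathbb L_{\mathcal M}\to\mathfrak n/\mathfrak n^2$ is therefore a quasi-isomorphism. Hence (4.2) gives $D_m\simeq\xi^*L_m$.

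Over $A$, the complex $L_m$ is $\bigoplus_{i>m}A\,dv_i\to\bigoplus_{i>m}A\,dt_i$. By the identifications at the start of Section 3,
$$H^0(\bar L_m)\cong H^1(\bar L_m)\cong\Sigma^{-1}V^{(m+1)}.$$
This representation lies in $\mathcal P$ and has degrees $\ge p^{m+1}-1$. Suppose $p^{m+1}-1-b\ge s+2$. Then Proposition 4.1 applies to $\Sigma^{-c}L_m$ for each $0\le c\le b$. Filtering $Y$ by its weights shows that $D_m$ is null.

Now let $k\ge2$, and induct on $k$. Consider the Koszul and de Rham complexes of $D_m$:
$$\Lambda^k\to\Lambda^{k-1}\otimes\operatorname{Sym}^1\to\dots\to\operatorname{Sym}^k,\qquad\quad \operatorname{Sym}^k\to\operatorname{Sym}^{k-1}\otimes\Lambda^1\to\dots\to\Lambda^k .$$
Their interior terms are null. The first complex is exact. The second is exact unless $p\mid k$. In that case the Cartier isomorphism identifies its cohomology groups with the $(\operatorname{Sym}^{k/p-i}\otimes\Lambda^i)^{(1)}$, which are null.

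Fix $s$ and $b$, take $m$ and then $n$ large, and let $Y$ be $b$-bounded. Write $h^i(Z)=H^i(G,Z\otimes Y)$. For $i\le s$, the two complexes give surjections
$$h^{i-k+1}(\operatorname{Sym}^k)\to h^i(\Lambda^k),\qquad h^{i-k+1}(\Lambda^k)\to h^i(\operatorname{Sym}^k).$$
Both targets vanish by induction on $i$. ∎

## 5. Proof of Theorem C

Fix $s,d,j$. Choose $q=p^a>\max(d,j,1)$, and put
$$j'=q+(s+2)^3q^2.$$
We will take $m$ large in terms of these numbers, and then $n$ large in terms of $m$. In particular we assume $p^{m+1}-1>d$, so that $R\Gamma(\mathcal M_m,\omega^d)=R\Gamma(\mathcal M,\omega^d)$.

For a $\Gamma_m$-comodule $Z$ with a commuting discrete $G$-action, put
$$\mathbb H(Z)=R\Gamma\big(G,R\Gamma(\mathcal M_m,\omega^d\otimes Z)\big).$$
We use the same notation for complexes. The comodule $B/\mathfrak n^lB$ is extended, so
$$\mathbb H(B/\mathfrak n^lB)=R\Gamma\big(G,E_{2d}/(p,\mathfrak m^l)\big).$$
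The map $\mu_l$ is induced by $\kappa\otimes A_m\to B/\mathfrak n^lB$. Likewise, $\mathbb H(\bar B\otimes_\kappa Y)=R\Gamma(G,\kappa(-d)\otimes Y)$ for a $G$-representation $Y$.

We factor $\mu_l$ through the subring
$$B'=B^q[x_1,\dots,x_m]\subset B,$$
generated by $A_m$ and the $q$-th powers. It is a $G$-stable subcomodule algebra containing $\kappa$. Give $B$ the filtration $F^l=\mathfrak n^lB$, and give $B'$ the induced filtration.

The monomials in $u,t_i,x_i$ with exponents in $[0,q)$ form a basis of $B$ over $B^q$. They also form a basis of $\operatorname{gr}B=\bar B[x_1,\dots,x_{n-1}]$ over its subring of $q$-th powers. Hence $B$ is filtered free over $B'$ on the monomials in the $y_i$ of (4.1) with exponents in $[0,q)$. Each $y_i$ has filtration 0 or 1.

**Lemma 5.1.** *For fixed $m$ and large $n$, the map $\mathbb H^s(\kappa\otimes A_m)\to\mathbb H^s(B'/F^q)$ is an isomorphism.*

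*Proof.* Let $\mathcal Z_0\subset\mathcal Z\subset\mathcal M_m$ be the closed substacks defined by $I$ and $I^q$. The $q$-th power Frobenius restricts to a map $\varphi:\mathcal Z\to\mathcal Z_0$. The bases above give
$$B'/F^q=(A_m/I^q)\otimes\bar B^{\,q}\cong\varphi^*\bar B.$$
By the projection formula,
$$\mathbb H(B'/F^q)=R\Gamma(G,\xi^*R\varphi_*\omega^d),$$
where $\xi$ is now regarded as a point of $\mathcal Z_0$. Up to a Frobenius automorphism of $\kappa$, the map in the statement is induced by the counit
$$R\Gamma(\mathcal Z,\omega^d)\otimes\mathcal O_{\mathcal Z_0}\longrightarrow R\varphi_*\omega^d.\tag{5.1}$$
Here $R\Gamma(\mathcal Z,\omega^d)=R\Gamma(\mathcal M_m,\omega^d)$, because $I^q$ lies in degrees $\geq q>d$.

The stack $\mathcal Z_0$ is a classifying stack over $\mathbb F_p$. By flat base change, the degree $\lambda$ part of $R^i\varphi_*\omega^d$ is the $i$-th cohomology, in internal degree $d+q\lambda$, of the Hopf algebroid
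$$\big(A_m/I^q,\ \Gamma_m/(I^q,t_1^q,\dots,t_m^q)\big).$$
This Hopf algebroid is finite-dimensional. If $\lambda<0$, the cohomology vanishes because $d+q\lambda<0$. If $\lambda=0$, the map (5.1) is an isomorphism, because the relations $t_i^q$ lie in degrees greater than $d$.

So each cohomology sheaf of the cone of (5.1) is finite-dimensional, independent of $n$, and concentrated in degrees $\lambda>0$. Corollary 4.2 finishes the proof. ∎

Let $\gamma_l$ be the fibre of $\mathbb H(B'/F^l)\to\mathbb H(B/F^l)$.

**Lemma 5.2.** *For large $m$, and then large $n$, the map $H^i\gamma_{j'}\to H^i\gamma_q$ is zero for all $i\le s+1$.*

*Proof.* Give the Amitsur complex $C^c=B^{\otimes_{B'}(c+1)}$ the tensor product filtration. There is a filtered $B'$-linear retraction $B\to B'$. Hence $C^\bullet/F^l$ resolves $B'/F^l$.

Let $J^\bullet$ be the kernel of the multiplication map from $C^\bullet$ to the constant cosimplicial ring $B$. Then
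$$\gamma_l=\mathbb H(J^\bullet/F^l).$$

Explicitly,
$$C^c=B[z_{i,r}:1\le i\le n,\ 1\le r\le c]/(z_{i,r}^q),$$
where $z_{i,r}$ is the difference of two consecutive copies of $y_i$. The monomials in the $z_{i,r}$ form a filtered $B$-basis, in which $z_{i,r}$ has the same filtration as $y_i$. The $z_{i,r}$ generate $J^c$.

Filter $C^\bullet$ by powers of $J^\bullet$. This filtration is finite in each cosimplicial degree. Its $e$-th graded piece is canonically the polynomial degree $e$ part of the cobar complex of
$$\operatorname{Sym}_B(\Omega)/(z^q:z\in\Omega).$$
Let $\mathcal H^{c,e}$ be the $c$-th cohomology of this piece. By (2.3), it vanishes unless $e\le cq$.

In the monomial basis, the differential of this cobar complex has coefficients in $\mathbb F_p$ and preserves the filtration of monomials. This has two consequences.

- The cohomology of the $e$-th piece modulo $F^l$ is $\mathcal H^{c,e}/F^l$.
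- The module $\mathcal H^{c,e}$ is filtered free on generators of filtration between 0 and $e$.

The second gives $F^{l+e}\mathcal H^{c,e}\subset\mathfrak n^l\mathcal H^{c,e}\subset F^l\mathcal H^{c,e}$. So the transition map factors as
$$\mathcal H^{c,e}/F^{l+e}\longrightarrow\mathcal H^{c,e}/\mathfrak n^l\longrightarrow\mathcal H^{c,e}/F^l.\tag{5.2}$$

The middle term has a finite equivariant filtration with quotients
$$\bar B\otimes_\kappa\operatorname{Sym}^k(\mathfrak n/\mathfrak n^2)\otimes_\kappa Z^{c,e},\qquad k<l.$$
Here $Z^{c,e}$ is the part of (2.3), for $D=D_m$, of cohomological degree $c$ and polynomial degree $e$. For $e\ge1$, the family $Z^{c,e}$ is null by Proposition 4.3.

We may therefore choose $m$, and then $n$, so large that $\mathbb H^i(\mathcal H^{c,e}/\mathfrak n^l)=0$ whenever
$$i,c\le s+1,\qquad 1\le e\le(s+1)q,\qquad l\le j'.$$

For $i\le s+1$, the group $H^i\gamma_l$ has a filtration, natural in $l$, with at most $(s+2)^2q$ graded pieces. Each is a subquotient of some $\mathbb H^{i-c}(\mathcal H^{c,e}/F^l)$ with $c$ and $e$ in this range. By (5.2), lowering $l$ by $(s+2)q$ induces zero on every graded piece. Doing this $(s+2)^2q$ times gives the zero map. ∎

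We now finish the proof. Suppose $\mu_{j'}(h)=0$. Then the image of $h$ in $\mathbb H^s(B'/F^{j'})$ comes from $H^s\gamma_{j'}$. By Lemma 5.2, it vanishes in $\mathbb H^s(B'/F^q)$. By Lemma 5.1, $h=0$.

Next take a class in $\mathbb H^s(B/F^{j'})$. By Lemma 5.2, its reduction modulo $F^q$ has zero boundary in $H^{s+1}\gamma_q$. This reduction therefore lifts to $\mathbb H^s(B'/F^q)$. By Lemma 5.1 it lies in the image of $\mu_q$. Since $q\ge j$, Theorem C follows. ∎

## 6. From cohomology to homotopy

Injectivity on $E_2$-terms is not enough, since a class could be hit by a new differential after localization. We exclude this by realizing the maps $\mu_j$ with spectra. From now on, degrees are topological and $\otimes$ between spectra is the smash product.

### 6.1. The K(n)-Adams tower

Write $K=K(n)$, and let $\bar K$ be the fibre of $S\to K$. Let $T_N$ be the cofibre of $\bar K^{\otimes N}\to S$. It is built from $N$ $K$-modules, so it is $K$-local. Note that $T_1=K$.

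The next lemma is in the spirit of [BL] and [BP]. We need its constants to be independent of $n$, so we give a proof.

**Lemma 6.1.** *Let $Y$ be an $E$-module with $\pi_*Y$ even and flat over $E_*$.*

1. *The kernel of $\pi_*Y\to\pi_*(Y\otimes T_N)$ is $\mathfrak m^N\pi_*Y$.*
2. *The image of $\pi_*(Y\otimes T_{2N})$ in $\pi_*(Y\otimes T_N)$ equals the image of $\pi_*Y$.*

*Proof.* Put $u_0=p$. For $0\le i<n$, let $F_i$ be the $\mathbb N$-indexed tower $\cdots\xrightarrow{u_i}E\xrightarrow{u_i}E$. Let $E_{(\bullet)}$ be the Day convolution of these towers over $E$. Then $E_{(0)}=E$.

The $N$-th graded piece is a sum of copies of $E/\mathfrak m$, one for each monomial of degree $N$ in the $u_i$. Each monomial lifts to $\pi_0E_{(N)}$ and maps to a generator of its summand. Induction on $N$ gives $\pi_*E_{(N)}=\mathfrak m^NE_*$.

We claim that the transition maps of $K\otimes E_{(\bullet)}$ are null as $E$-module maps. Each $u_i$ is zero in $K_0E$, so $K\otimes F_i$ is a sum of towers concentrated in single indices. Convolve with any tower $F'$. The summand in index 0 gives $K\otimes F'$. The summand in index $a\ge1$ gives a tower with terms $K\otimes\operatorname{gr}^{N-a}F'$ and null transition maps. The claim follows by induction on the number of factors.

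Put $Y_{(N)}=Y\otimes_EE_{(N)}$. Its homotopy is $\mathfrak m^N\pi_*Y$. The transition maps of this tower vanish on $K_*$. Its graded pieces are sums of copies of $E/\mathfrak m$, and hence of suspensions of $K$.

A composite of $N$ maps that vanish on $K_*$ becomes null when followed by any map to a spectrum built from $N$ $K$-modules. Applying this to the two towers gives maps over $Y$
$$f:Y\otimes\bar K^{\otimes N}\to Y_{(N)},\qquad g:Y_{(N)}\to Y\otimes\bar K^{\otimes N}.$$
This proves (1).

The difference $gf-1$ factors through $\Sigma^{-1}Y\otimes T_N$. Hence $gf\iota=\iota$, where $\iota:Y\otimes\bar K^{\otimes2N}\to Y\otimes\bar K^{\otimes N}$ is the transition map.

Let $w$ be the boundary of a class in $\pi_*(Y\otimes T_{2N})$. It vanishes in $\pi_*Y$. Since $\pi_*Y_{(N)}\to\pi_*Y$ is injective, $f\iota w=0$. Thus $\iota w=0$, which proves (2). ∎

### 6.2. Realizing the comparison

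Let $E^a=L_K(E^{\otimes(a+1)})$. The cosimplicial ring $\pi_*E^\bullet$ is the continuous cochain complex of $G$ with coefficients in $E_*$ [DH]. Its terms are flat over $E_*$.

The locally constant cochains with values in $W(\kappa)$ form a cosimplicial subring of ind-étale $\mathbb Z_p$-algebras. An ind-étale extension of $\pi_0$ lifts uniquely to an $\mathbb E_\infty$-algebra, and maps out of the lift correspond to maps on $\pi_0$ [Lu, §7.5]. We obtain a map $W^\bullet\to E^\bullet$ of cosimplicial $\mathbb E_\infty$-algebras over $S_p$. Each $W^a$ is flat over $S$.

Consider the bicosimplicial spectra
$$Z^{a,b}=W^a\otimes BP^{\otimes(b+1)},\qquad Y^{a,b}=E^a\otimes BP^{\otimes(b+1)}.$$
Fix an integer $M\ge0$, independent of $n$, and define
$$P=\operatorname{Tot}\tau_{\le M}Z^{\bullet,\bullet},\qquad Q_N=\operatorname{Tot}\tau_{\le M}(Y^{\bullet,\bullet}\otimes T_N).$$
There are commutative squares, compatible as $N$ varies:
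$$\begin{array}{ccc}S&\longrightarrow&T_N\\ \downarrow&&\downarrow\\ P&\longrightarrow&Q_N.\end{array}\tag{6.1}$$

Suppose we are given, for each $n$, a tower of abelian groups indexed by $N$. Call this system *negligible* if for each $N$ there is $N'\geq N$ such that the map from level $N'$ to level $N$ is zero for all large $n$. Negligible systems are closed under subobjects, quotients and extensions.

**Proposition 6.2.** *Let $X$ be a rationally trivial finite spectrum. For every $i$, the kernel and cokernel of $\pi_i(P\otimes X)\to\pi_i(Q_N\otimes X)$ are negligible.*

*Proof.* The spectra $X$ satisfying the conclusion form a thick subcategory. So we may take $X=S/p$.

Filter both sides by their levelwise Postnikov towers. Totalization preserves upper bounds on homotopy groups. So for fixed $i$, only finitely many layers $\pi_t$ matter, and their range does not depend on $n$. It suffices to compare, for each fixed $t$, the total complexes of $\pi_tZ^{\bullet,\bullet}$ and $\pi_t(Y^{\bullet,\bullet}\otimes T_N)$ after derived reduction modulo $p$.

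By Lemma 6.1, we may replace the second group by $\pi_tY^{\bullet,\bullet}/\mathfrak m^N$, with negligible error. Its $p$-torsion is killed by the transition from $N$ to $N-1$. So we may also replace derived reduction by ordinary reduction.

For odd $t$, both sides are now zero. Let $t=2d$. The source is the tensor product of the cochain complex $C^*(G,\kappa)$ with the degree $2d$ cobar complex of $BP_*/p$. The target, in the $b$-direction, is the cobar complex of an extended comodule. It therefore reduces to $C^*(G,E_{2d}/(p,\mathfrak m^N))$.

The induced map on cohomology is $\mu_N$. Its kernel and cokernel are negligible by Theorem C. ∎

**Proposition 6.3.** *Let $X$ be finite. For large $n$, the map $\pi_0X_p\to\pi_0L_KX$ is injective, and $\pi_0X$ and $\pi_0L_KX$ have the same Hurewicz image in $K_0X$.*

*Proof.* First suppose that $X$ is rationally trivial. Evaluation at $a=0$ gives a map
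$$P\to P^0=\operatorname{Tot}\tau_{\le M}(W^0\otimes BP^{\otimes(\bullet+1)}).$$
The Adams–Novikov resolution of the connective spectrum $W^0$ converges, and its $E_2^{s,t}$ vanishes for $t<2s$. So the fibre of $W^0\to P^0$ is $\lfloor M/2\rfloor$-connective. Choose $M$ large in terms of $X$ alone. Then
$$\pi_0(P^0\otimes X)=W(\kappa)\otimes\pi_0X.$$
In particular, $\pi_0X\to\pi_0(P\otimes X)$ is injective for every $n$.

The spectrum $P$ does not depend on $N$. So Proposition 6.2 gives an $N$ such that $\pi_0(P\otimes X)\to\pi_0(Q_N\otimes X)$ is injective for all large $n$. By (6.1), $\pi_0X\to\pi_0(T_N\otimes X)$ is injective. This map factors through $\pi_0L_KX$, which proves the first assertion.

Now let $z\in\pi_0L_KX$, with Hurewicz image $h(z)\in K_0X$. The image of $h(z)$ in $\pi_0(Q_1\otimes X)$ lifts to every $\pi_0(Q_N\otimes X)$. For large $n$, Proposition 6.2 shows that it comes from $\pi_0(P\otimes X)$.

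Project to cosimplicial bidegree $(0,0)$. Since $M$ is large, the truncation does not affect $\pi_0(-\otimes X)$. We find that the image of $h(z)$ in $K_0(E\otimes BP\otimes X)$ comes from $\pi_0(P^0\otimes X)=W(\kappa)\otimes\pi_0X$.

The map $K_*W^0=\kappa\otimes K_*\to K_*(E\otimes BP)$ is injective, because it is a nonzero linear map out of a graded field. By the Künneth isomorphism, $1\otimes h(z)$ lies in the subspace $\kappa\otimes h(\pi_0X)$ of $\kappa\otimes K_0X$. Hence $h(z)\in h(\pi_0X)$.

Finally, let $X$ be any finite spectrum. Choose $e$ so that $p^{e-1}$ kills the torsion in $\pi_0X$ and in $\pi_{-1}X$. Apply the preceding case to $X/p^e$.

The torsion subgroup of $\pi_0X_p$ injects into $\pi_0(X/p^e)$. So the kernel of $\pi_0X_p\to\pi_0L_KX$ is torsion-free. It is also torsion, because $\mathbb Z_p\subset E_0$ shows that $S_p\to L_KS$ is rationally split injective. Hence it is zero.

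By the choice of $e$, the groups $\pi_0(X/p^e)$ and $\pi_0X$ have the same image in $\pi_0(X/p)$. Also $K_0X\to K_0(X/p)$ is injective. So the assertion about Hurewicz images passes from $X/p^e$ to $X$. ∎

### 6.3. Proofs of the main results

*Proof of Theorem B.* Parts (1) and (2) are Proposition 6.3 applied to $DX\otimes X'$, where $DX$ is the Spanier–Whitehead dual.

For (3), part (2) gives a map $f:X\to X'$ that is a $K(n)$-equivalence. The cells of its cofibre lie in a range of dimensions that depends only on $X$ and $X'$. For large $n$, the Atiyah–Hirzebruch spectral sequence for its $K(n)$-homology therefore collapses. So the cofibre has no mod $p$ homology. Being finite and $p$-local, it is zero. ∎

*Proof of Theorem A.* Let $F$ be the fibre of $S_p\to\prod_{n\in\mathcal N}L_{K(n)}S$. By Theorem B(1), the map $F\to S_p$ vanishes on every finite spectrum mapping to $F$. That is, it is phantom.

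Let $\mathbb I$ denote Brown–Comenetz duality, so that
$$[F,\mathbb IZ]=\operatorname{Hom}\big(\pi_0(F\otimes Z),\mathbb Q/\mathbb Z_{(p)}\big).$$
Every class in $\pi_0(F\otimes Z)$ comes from a finite spectrum mapping to $F$. So every phantom map into $\mathbb IZ$ is null.

The groups $\pi_iS$ are finitely generated over $\mathbb Z_{(p)}$, so $S_p\simeq\mathbb I\mathbb IS$. Hence $F\to S_p$ is null, and $S_p\to\prod_{n\in\mathcal N}L_{K(n)}S$ has a retraction. Smashing with a finite spectrum $X$ commutes with products, completion and localization. This gives the natural retraction for $X$. ∎

*Proof of Corollary D.* For each $n\ge1$, the Bousfield–Kuhn functor $\Phi_n$ on the pointed homotopy category satisfies $\Phi_n\Omega^\infty\simeq L_{K(n)}$ [Ku]. Bounded-above spectra are $K(n)$-acyclic, so $\Phi_n\Omega^\infty\tau_{\ge k}\simeq L_{K(n)}$. Now apply parts (1) and (3) of Theorem B. ∎
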